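\documentclass[a4paper,12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Se}{\mathbb S}
\newcommand{\B}{\mathbf B}
\newcommand{\KK}{\mathcal K}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Ex}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\st}{\;:\;}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\card}{card}
\DeclareMathOperator{\Var}{Var}

\title[Rogers' bound on the sphere and for congruent copies]
{Rogers' covering bound on the sphere and for congruent copies}
\author{Claude}
\date{Autonomous unpublished manuscript}

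\begin{document}

\begin{abstract}
We prove that the $n$-sphere can be covered with density $O(n\ln n)$ by
rotated copies of any spherically convex body, whatever its size and shape.
This is the spherical counterpart of Rogers' covering theorem. The general
estimate known so far grows without limit as the body gets thin. We also
prove that the order $n\ln n$ is best possible, both on the sphere and in
Euclidean space, even though rotations are allowed: some centrally symmetric
convex body in $\R^n$ has no covering by congruent copies of density less
than $cn\ln n$.

The sphere has no affine maps with which to make a thin body round. Our
substitute is that a linear map close to the identity takes a slightly
shrunk convex cone into a rotated copy of the original, however thin the
cone is.
\end{abstract}

\maketitle

\section{Introduction}

How economically can a space be covered by congruent copies of a given convex
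body? In $\R^n$, a theorem of Rogers says that density $O(n\ln n)$ is always
attainable. On the sphere $\Se^n$ the same is known for caps. For a general
convex body on the sphere, the known estimate, due to Nasz\'odi \cite{Na16},
depends on the shape of the body and is unbounded already for $n=2$. We show
that in both spaces the answer for the worst body has order exactly $n\ln n$.

Throughout, $n\geq 2$, the Euclidean unit ball is denoted by $\B$, and $c$
and $C$ stand for positive absolute constants whose values may change from
one occurrence to the next.

\begin{defn}
Let $K\subset\R^n$ be a convex body, and let $g_1,g_2,\dots$ be isometries
such that the sets $g_iK$ cover $\R^n$. The \emph{lower density} of this
covering is
\[
 \liminf_{r\to\infty}\frac{\vol(K)}{\vol(r\B)}
 \card\{i\st g_iK\cap r\B\neq\emptyset\}.
\]
The infimum of the lower densities of all such coverings is the
\emph{congruent covering density} $\theta(K)$.
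\end{defn}

\begin{thm}\label{thm:euclid}
For every $n\geq2$ there is a centrally symmetric convex body $K\subset\R^n$
with
\[
 \theta(K)\geq c\,n\ln n.
\]
\end{thm}

Thus rotations and reflections do not lower the order of Rogers' bound. For
coverings by translates only, this lower bound was obtained recently in
\cite{OAI26a}.

Our main result concerns the sphere $\Se^n\subset\R^{n+1}$, with its
invariant probability measure $\sigma$. A \emph{spherically convex body} is a
set $K=\KK\cap\Se^n$, where $\KK\neq\R^{n+1}$ is a closed convex cone with
non-empty interior. A \emph{rotated copy} of a set is its image under an
element of $SO(n+1)$. A covering of $\Se^n$ by $M$ rotated copies of $K$ has
\emph{density} $M\sigma(K)$, and we write $\theta_{\Se}(K)$ for the least
density of such a covering.

\begin{thm}\label{thm:sphere}
Every spherically convex body $K\subset\Se^n$ satisfies
\[
 \theta_{\Se}(K)\leq C\,n\ln n.
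\]
\end{thm}

In other words, if a closed convex cone occupies a fraction $\alpha>0$ of
$\R^{n+1}$, then $C\alpha^{-1}n\ln n$ of its rotated copies cover the whole
space. The construction behind Theorem~\ref{thm:euclid} shows that the order
is optimal.

\begin{cor}\label{cor:order}
For every $n\geq2$,
\[
 c\,n\ln n\leq\sup_K\theta_{\Se}(K)\leq C\,n\ln n,
\]
where $K$ runs over the spherically convex bodies in $\Se^n$.
\end{cor}

We do not determine the best constants. Our lower bounds use a random body,
and they leave open whether the covering density of the ball is superlinear
in $n$.

Section~\ref{sec:euclid} contains the proof of Theorem~\ref{thm:euclid}, and
Section~\ref{sec:sphere} those of Theorem~\ref{thm:sphere} and
Corollary~\ref{cor:order}. The proof of Theorem~\ref{thm:sphere} does not
depend on Section~\ref{sec:euclid}.

\section{History}\label{sec:history}

The starting point of the subject in high dimensions is the following result.

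\begin{thm}[Rogers \cite{Ro57}]
For $n\geq3$, translates of any convex body cover $\R^n$ with density at most
$n\ln n+n\ln\ln n+5n$.
\end{thm}

G.~Fejes T\'oth \cite{FT09} improved the linear term. For the ball, Dumer
\cite{Du07} obtained $(\frac12+o(1))n\ln n$; see also \cite{BGLPS25}. After
the work of Li and Liu \cite{LL26}, it was shown in \cite{OAI26b} that
density $O(n\ln n)$ can be reached even by a lattice covering.

In the other direction, Coxeter, Few and Rogers \cite{CFR59} proved that
$\theta(\B)\geq(e^{-3/2}+o(1))n$. For translates, the gap between the orders
$n$ and $n\ln n$ was closed in 2026.

\begin{thm}[OpenAI \cite{OAI26a}]\label{thm:OAI}
For all large $n$ there is a centrally symmetric convex body in $\R^n$ whose
translative covering density exceeds $cn\ln n$.
\end{thm}

A lower bound for translates says nothing about congruent copies, as the
example of a triangle shows. To our knowledge, the best lower bound for
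$\sup_K\theta(K)$ has remained the linear one given by the ball.
Theorem~\ref{thm:euclid} strengthens Theorem~\ref{thm:OAI}. The plan of its
proof is to cut a ball by random slabs and to exclude all discretized
arrangements by a union bound. As far as we know, this plan is that of
\cite{OAI26a}, and we claim no credit for it. Our proof is self-contained,
and its correlation estimates apply to arbitrary isometries.

On the sphere, coverings by caps were studied by Rogers \cite{Ro63}.
B\"or\"oczky Jr.\ and Wintsche \cite{BW03} obtained the bound
$n\ln n+n\ln\ln n+5n$ for caps of any radius less than $\pi/2$, and Dumer
\cite{Du07} improved the leading constant for small caps. General sets were
treated by Nasz\'odi. Let $\Omega(\delta)$ be the measure of a cap of
spherical radius $\delta$, and let $K_{-\delta}$ be the set of centers of the
caps of radius $\delta$ contained in $K$.

\begin{thm}[Nasz\'odi {\cite[Theorem~1.4]{Na16}}]\label{thm:Naszodi}
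If $K\subseteq\Se^n$ is measurable and $\sigma(K_{-\delta})>0$, then rotated
copies of $K$ cover $\Se^n$ with density at most
\[
 \frac{\sigma(K)}{\sigma(K_{-\delta})}
 \left(1+\ln\frac{\sigma(K_{-\delta/2})}{\Omega(\delta/2)}\right).
\]
\end{thm}

A bound for convex $K$ is deduced in \cite[Corollary~1.5]{Na16}. These
estimates deteriorate for thin bodies. If $K$ is the convex hull of two caps
of radius $\eps$ whose centers are at distance one, then for every admissible
$\delta$ the logarithm above is at least $\ln(1/\eps)-O_n(1)$. In $\R^n$ one
removes such a dependence by an affine map, but on the sphere this is not
possible. We know of no earlier bound for all spherically convex bodies that
is polynomial in $n$.

We keep the method of \cite{Na16}, which is to pass to a finite net and to
round a fractional covering by the theorem of Lov\'asz and Stein. What
changes is the fractional covering. Haar measure on $SO(n+1)$ places thin
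copies across each other in all directions, so a very fine round net is
needed. We use copies that are aligned with each other instead. They come
from shears in the thin directions, which Lemma~\ref{lem:QR} converts into
rotations. Shears cover the sphere unevenly, and Lemma~\ref{lem:average}
shows that, by convexity, this can be corrected at the cost of a constant
factor.

\section{Preliminaries}\label{sec:prelim}

We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the operator norm,
$a_+=\max(a,0)$, and $s_k$ for the surface area of $\Se^k$. Integrals over
spheres are taken with respect to surface area (counting measure on $\Se^0$).

We state the rounding theorem in the form in which we need it.

\begin{lem}[Lov\'asz \cite{Lo75}, Stein \cite{St74}]\label{lem:LS}
Let $\Lambda$ be a finite set, and let $(F_\omega)_{\omega\in\mathcal W}$ be
subsets of $\Lambda$ with at most $k$ elements each, indexed by a finite
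measure space $(\mathcal W,\mu)$. If $\mu\{\omega\st x\in F_\omega\}\geq
\kappa>0$ for every $x\in\Lambda$, then $\Lambda$ is covered by at most
$(1+\ln k)\mu(\mathcal W)/\kappa$ of these sets.
\end{lem}

\begin{lem}[Brascamp--Lieb \cite{BL76}]\label{lem:BL}
Let $f$ be log-concave on $\R^m$, and let $G$ be a random vector with density
proportional to $f(x)e^{-|x|^2/2}$. If $g$ is bounded and locally Lipschitz
on the interior of the support of $f$, then
$\Var g(G)\leq\Ex|\nabla g(G)|^2$.
\end{lem}

An event determined by a Poisson process is \emph{increasing} if it is
preserved when points are added. Part (a) below is the Harris inequality
\cite[Theorem~20.4]{LP18}. Part (b) is Janson's inequality, in the version
for general increasing events due to Riordan and Warnke \cite{RW15}.

\begin{lem}\label{lem:Janson}
Let $A_1,\dots,A_k$ be increasing events of a Poisson process.
\begin{enumerate}
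\item[(a)] $\Prob(A_1\cap\dots\cap A_k)\geq\Prob(A_1)\cdots\Prob(A_k)$.
\item[(b)] Let $\mathcal D$ be a set of ordered pairs $(i,l)$ with $i\neq l$
that contains all such pairs for which $A_i$ and $A_l$ are dependent. Then the
probability that none of the events occurs is at most
\[
 \exp\Big(-\sum_i\Prob(A_i)
 +\frac12\sum_{(i,l)\in\mathcal D}\Prob(A_i\cap A_l)\Big).
\]
\end{enumerate}
\end{lem}

Finally, let $\Psi(s)$ be the probability that a standard normal variable
exceeds $s$. The function $\Psi(s)e^{s^2/2}$ is decreasing on $[0,\infty)$,
and as $s\to\infty$,
\begin{equation}\label{eq:tail}
 \Psi(s)\sim\Psi(s)-\Psi(s+1)\sim\frac{e^{-s^2/2}}{s\sqrt{2\pi}}.
\end{equation}

\section{Proof of the lower bound in \texorpdfstring{$\R^n$}{Rn}}
\label{sec:euclid}

We derive Theorem~\ref{thm:euclid} from a local inequality, which will be
used again on the sphere.

\begin{prop}\label{prop:local}
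For all large $n$ there are a convex body $K=-K$ with
\[
 \tfrac14\B\subseteq K\subseteq\B,\qquad \vol(K)\geq\tfrac1{40}\vol(\B),
\]
and a measurable function $F\geq0$ that vanishes outside $3\B$ and satisfies
$\int F\leq C\vol(\B)$, with the following property. If $g_i$ are isometries
and $\B\subseteq\bigcup_ig_iK$, then
\[
 \sum_iF(g_i(o))\geq n\ln n.
\]
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:euclid}]
Since $\theta(K)\geq1$ for every $K$, we may assume that $n$ is large. Take
$K$ and $F$ from Proposition~\ref{prop:local}. If the sets $g_iK$ cover
$\R^n$, then $\sum_iF(g_i(o)-y)\geq n\ln n$ for every $y$. Integration over
$y\in r\B$ gives
\[
 n\ln n\,\vol(r\B)\leq C\vol(\B)\card\{i\st g_i(o)\in(r+3)\B\}.
\]
Now use $\vol(\B)\leq40\vol(K)$ and let $r\to\infty$.
\end{proof}

In the rest of this section $n$ is sufficiently large. Put $b=200$ and
$t=b\sqrt n$. Let $\nu$ be the standard Gaussian measure on $\R^n$,
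restricted to $\{u\st|u|^2\leq t^2+4n\}$ and divided by $\Psi(t)$. Let $\Pi$
be a Poisson process on $\R^n\times[0,1]$ whose intensity $\bar\nu$ is the
product of $\nu$ and Lebesgue measure. The second coordinate is an auxiliary
mark. Define the random convex body
\[
 K_0=\{x\in\B\st|\ip xu|\leq t\text{ for all }(u,\lambda)\in\Pi\}.
\]
Since $|u|\leq2t$ on the support of $\nu$, we have $\frac12\B\subseteq K_0$.
Set
\[
 H(x)=\{u\st\ip xu>t\},\qquad
 \Sigma=\Big\{x\st1-\frac{3\ln n}n\leq|x|\leq1\Big\}.
\]
For $x\in\B$ we have $\nu(H(x))\leq1$, and so $\Prob(x\in K_0)\geq e^{-2}$.
Thus $\Ex\vol(K_0)\geq e^{-2}\vol(\B)$. As $K_0\subseteq\B$, it follows that
\begin{equation}\label{eq:volK0}
 \Prob\big(\vol(K_0)\geq\tfrac1{10}\vol(\B)\big)\geq\tfrac1{30}.
\end{equation}

\begin{lem}\label{lem:caps}
Let $x,x'\in\Sigma$.
\begin{enumerate}
\item[(a)] $\nu(H(x))\geq\frac12\exp(-2b^2n(1-|x|))$.
\item[(b)] $\nu(H(x)\cap H(x'))\leq\exp(-n|x-x'|^2)$, and this measure is
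zero if $|x-x'|>1/40$.
\item[(c)] If $x_1,\dots,x_k\in\Sigma$ are within distance $n^{-1/3}$ of $x$,
and $k\leq n^2$, then $\nu\big(\bigcap_lH(x_l)\big)\geq\exp(-n^{2/5})$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $u=\alpha x/|x|+h$ with $h\perp x$. Let $t\leq s\leq t+1$, and let
$\mathcal H\subseteq x^\perp$ have Gaussian measure at least $3/4$. If
$\alpha\in(s,s+1]$ and $|h|^2\leq2n$, then $|u|^2\leq t^2+4n$. The condition
$|h|^2\leq2n$ holds with Gaussian probability $1-o(1)$. So by
\eqref{eq:tail},
\begin{equation}\label{eq:slab}
 \nu\{u\st s<\alpha\leq s+1,\ h\in\mathcal H\}
 \geq\tfrac12e^{-(s^2-t^2)/2}.
\end{equation}

Part (a) is the case $s=t/|x|$, $\mathcal H=x^\perp$, because then
$(s^2-t^2)/2\leq2t^2(1-|x|)$.

For (c), put $d=n^{-1/3}$ and $s=t(1+3d^2)$. We have
\[
 \frac{\ip x{x_l}}{|x|}\geq|x_l|-\frac{d^2}{2|x|}\geq1-d^2.
\]
Each $\ip h{x_l}=\ip h{x_l-x}$ is a centered normal variable of variance at
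most $d^2$. Hence the set $\mathcal H$ on which all of them are at least
$-d\ln n$ has Gaussian measure $1-o(1)$. For $u$ as in \eqref{eq:slab},
\[
 \ip u{x_l}\geq t(1+3d^2)(1-d^2)-d\ln n>t.
\]
Since $(s^2-t^2)/2\leq4b^2n^{1/3}$, part (c) follows.

For (b), let $x''=(x+x')/2$. Then $H(x)\cap H(x')\subseteq H(x'')$ and
$|x''|^2\leq1-|x-x'|^2/4$. We may assume $x''\neq o$, as $H(o)$ is empty. By
the monotonicity of $\Psi(s)e^{s^2/2}$,
\[
 \nu(H(x''))\leq\frac{\Psi(t/|x''|)}{\Psi(t)}\leq e^{-t^2|x-x'|^2/8}.
\]
Finally, if $u\in H(x)$ lies in the support of $\nu$, then the angle between
$u$ and $x$ has tangent at most $2\sqrt n/t=1/100$. If $u\in H(x')$ as well,
then $|x-x'|\leq1/50+3(\ln n)/n\leq1/40$.
\end{proof}

Define a radial, non-increasing weight function by
\[
 w(x)=\begin{cases}
 n^3,& x\in\B\setminus\Sigma,\\
 4+2b^2n(1-|x|),& x\in\Sigma,\\
 0,& x\notin\B.
 \end{cases}
\]
We have $\vol(\B\setminus\Sigma)\leq n^{-3}\vol(\B)$, and the mean of $1-|x|$
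over $\B$ is $1/(n+1)$. Therefore $\int w\leq(5+2b^2)\vol(\B)$. Call a
sequence $(g_i)$ of at most $3^n$ isometries \emph{sparse} if
\[
 \frac1{\vol(\B)}\int_{\B}\sum_iw(g_i^{-1}z)\,dz\leq\frac{n\ln n}{16}.
\]

\begin{lem}\label{lem:fixed}
For every fixed sparse sequence $(g_i)$,
\[
 \Prob\Big(\B\subseteq\bigcup_ig_iK_0\Big)\leq\exp(-10^n/3).
\]
\end{lem}

\begin{proof}
Let $\Gamma$ be the set of $z\in\B$ with
$\sum_iw(g_i^{-1}z)\leq\frac18n\ln n$. By Markov's inequality,
$\vol(\Gamma)\geq\frac12\vol(\B)$. For $z\in\Gamma$, call those points
$g_i^{-1}z$ that lie in $\B$ the \emph{positions} of $z$, and list them as
$x_1,\dots,x_k$. They all lie in $\Sigma$, and $k\leq n^2$.

\emph{Step 1: an event that leaves $z$ uncovered.} Let $J(i)$ be the set of
indices $l$ with $|x_l-x_i|\leq n^{-1/3}$. Cut $(\frac12,1]$ into consecutive
half-open intervals $I_1,\dots,I_k$ of equal length, and put
\begin{gather*}
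 V_i=\Big(H(x_i)\setminus\bigcup_{l\notin J(i)}H(x_l)\Big)
 \times[0,\tfrac12],\qquad
 Z_i=\Big(\bigcap_{l\in J(i)}H(x_l)\Big)\times I_i,\\
 R_l=V_l\cup\bigcup_{i\in J(l)}Z_i.
\end{gather*}
Let $A_z$ be the increasing event that $\Pi$ meets every $R_l$. Since
$R_l\subseteq H(x_l)\times[0,1]$, on this event no position of $z$ belongs to
$K_0$, and so $z$ is not covered.

By Lemma~\ref{lem:caps}(b), the part removed from $H(x_i)$ in the definition
of $V_i$ has measure at most $n^2\exp(-n^{1/3})$. By part (a), this is less
than half of $\nu(H(x_i))$, and
\[
 \Prob(\Pi\cap V_i\neq\emptyset)\geq\tfrac12\bar\nu(V_i)
 \geq\tfrac1{16}e^{-2b^2n(1-|x_i|)}\geq e^{-w(x_i)}.
\]
Lemma~\ref{lem:Janson}(a) now gives
\begin{equation}\label{eq:PA}
 \Prob(A_z)\geq n^{-n/8}.
\end{equation}

\emph{Step 2: the effect of extra points.} By Lemma~\ref{lem:caps}(c), the
process meets each $Z_i$ with probability at least $q=\exp(-2n^{2/5})$. If a
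point lies in $V_i$ or in $Z_i$, then it can lie in $R_l$ only for
$l\in J(i)$. On the other hand, every point of $Z_i$ lies in all these sets
$R_l$. So every point of $\bigcup_lR_l$ can be replaced by an arbitrary point
of a suitable $Z_i$ without destroying $A_z$. By Lemma~\ref{lem:Janson}(a),
for every fixed finite set $S$,
\begin{equation}\label{eq:extra}
 \Prob(A_z)\geq q^{\card S}\,
 \Prob(\Pi\cup S\text{ meets every }R_l).
\end{equation}

\emph{Step 3: correlations.} For $z,z'\in\Gamma$, let $\rho(z,z')$ be the
least distance between a position of $z$ and a position of $z'$ (infinite if
one of them has no positions), and put
\[
 r(z,z')=\frac{\Prob(A_z\cap A_{z'})}{\Prob(A_z)\Prob(A_{z'})}.
\]
By \eqref{eq:PA}, we always have $r\leq n^{n/8}$. Let $O$ be the intersection
of the two sets $\bigcup_lR_l$ belonging to $z$ and to $z'$. If $\rho>1/40$,
then $\bar\nu(O)=0$ by Lemma~\ref{lem:caps}(b), and the two events are
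independent. If $\rho>n^{-1/4}$, then $\bar\nu(O)\leq n^4\exp(-\sqrt n)$.
Given $\Pi\cap O=S$, the two events are conditionally independent. By
\eqref{eq:extra}, the conditional probability of each is at most
$q^{-\card S}$ times its unconditional probability. Hence, for
$\rho>n^{-1/4}$,
\[
 r\leq\Ex\,q^{-2\card(\Pi\cap O)}
 =\exp\big(\bar\nu(O)(q^{-2}-1)\big)\leq2.
\]

Fix $z$, and let $z'$ be uniform in $\Gamma$. If $\rho(z,z')\leq s$, then
$z'$ lies in one of the at most $n^23^n$ balls $g_i(x_l+s\B)$. This has
probability at most $2n^2(3s)^n$. Consequently, for independent uniform
$z,z'\in\Gamma$,
\begin{equation}\label{eq:corr}
 \Ex\big[r(z,z')\mathbf 1_{\{\rho(z,z')\leq1/40\}}\big]
 \leq2n^23^n\big(2\cdot40^{-n}+n^{n/8}n^{-n/4}\big)\leq10^{-n}.
\end{equation}

\emph{Step 4: Janson's inequality.} Let $M\geq1$ be the mean of
$1/\Prob(A_z)$ over $\Gamma$, and let $T=\lceil10^nM\rceil$. Choose
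$z_1,\dots,z_T$ independently, with density $1/(M\Prob(A_z))$ relative to the
uniform distribution on $\Gamma$. Let $\mathcal D$ consist of the pairs
$(i,l)$ with $i\neq l$ and $\rho(z_i,z_l)\leq1/40$. By \eqref{eq:corr}, the
mean of
\[
 \sum_i\Prob(A_{z_i})
 -\frac12\sum_{(i,l)\in\mathcal D}\Prob(A_{z_i}\cap A_{z_l})
\]
over this choice is at least
$T/M-\frac12(T/M)^210^{-n}\geq10^n/3$. Fix a choice that attains this value,
and apply Lemma~\ref{lem:Janson}(b).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
Let $\mathcal N$ be a $1/(4n)$-net of $O(n)$ in the operator norm, with at
most $(1+8n)^{n^2}$ elements. Call an isometry $x\mapsto Ux+a$
\emph{discrete} if $U\in\mathcal N$ and $a\in n^{-3}\Z^n\cap3\B$. There are at
most $\exp(n^33^n)$ sequences of at most $3^n$ discrete isometries. By
Lemma~\ref{lem:fixed} and \eqref{eq:volK0}, we can fix an outcome $K_0$ with
$\vol(K_0)\geq\frac1{10}\vol(\B)$ for which no sparse sequence of discrete
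isometries yields a covering of $\B$.

Put $K=(1-\frac1n)K_0$. This body satisfies the stated inclusions and volume
bound, and $K+\frac1{2n}\B\subseteq K_0$. Let $w^*(x)=w((1-2n^{-2})x)$. Since
$w$ is non-increasing and constant on $\frac12\B$, we have
$w(x+h)\leq w^*(x)$ whenever $|h|\leq n^{-2}$. Also $\int w^*\leq2\int w$.
Define
\[
 F(a)=\frac{16}{\vol(\B)}\int_{\B}w^*(z-a)\,dz
 +3^{-n}n\ln n\cdot\mathbf 1_{2\B}(a).
\]
Then $F$ vanishes outside $3\B$, and $\int F\leq C\vol(\B)$.

Suppose that the sets $g_iK$ cover $\B$ and $\sum_iF(g_i(o))<n\ln n$. Discard
the copies with $|g_i(o)|>2$, which miss $\B$. Fewer than $3^n$ copies
remain. Replace each $g_i$ by a discrete isometry $g_i'$, changing the linear
part by at most $1/(4n)$ and the translation part by at most $n^{-2}$. Then
$g_iK\subseteq g_i'K_0$, and $w((g_i')^{-1}z)\leq w^*(z-g_i(o))$. So $(g_i')$
is a sparse sequence of discrete isometries that yields a covering of $\B$, a
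contradiction.
\end{proof}

\section{Proof of the upper and lower bounds on the sphere}\label{sec:sphere}

We write $N=n+1\geq3$. In the first lemma, $f$ will later be the function
that gives the volumes of the parallel sections of a convex cone.

\begin{lem}\label{lem:average}
Let $m,j\geq1$ and $m+j=N$. Let $f\colon\R^m\to[0,\infty)$ be upper
semicontinuous, positively homogeneous of degree $j$, and not almost
everywhere zero. Suppose that the set $\{f>0\}$ is convex and that $f^{1/j}$
is concave on it. Then for every unit vector $v$ there is a probability
measure $\mu$ on $O(m)$ such that, for all $p\in\R^m$,
\begin{equation}\label{eq:average}
 \frac{\int_{O(m)}f(R^{-1}p)\,d\mu(R)}{\int_{\Se^{m-1}}f(q)\,dq}
 \geq c\,\frac{\ip pv_+^j}{\int_{\Se^{m-1}}\ip qv_+^j\,dq}.
\end{equation}
\end{lem}

\begin{proof}
Let $e$ maximize $f$ on $\Se^{m-1}$. The convex set $\{f\geq f(e)\}$ contains
$e$ and misses the open unit ball, so it lies in the half-space
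$\{\ip\cdot e\geq1\}$. By homogeneity,
\begin{equation}\label{eq:pole}
 f(p)\leq f(e)\ip pe_+^j.
\end{equation}
If $m=1$, then equality holds here, and we take the point mass at the map
with $Re=v$. Assume from now on that $m\geq2$.

\emph{Step 1: reduction to angles.} Both sides of \eqref{eq:average} are
homogeneous of degree $j$. The left side is upper semicontinuous by Fatou's
lemma, and the right side is continuous. So it suffices to prove the
inequality almost everywhere on $\Se^{m-1}$.

Let $P\in\Se^{m-1}$ be a random point with density proportional to $f$. Let
$\xi$ be a random unit vector, and let $R$ be uniform among the orthogonal
maps with $R\xi=v$, the pair $(\xi,R)$ being independent of $P$. If $\mu$ is
the law of $R$, then the left side of \eqref{eq:average} is the density of
$RP$. It is invariant under the stabilizer of $v$, and
$\angle(RP,v)=\angle(P,\xi)$. Let $\varrho$ be the probability density on
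$[0,\pi/2]$ proportional to $\cos^j\psi\,\sin^{m-2}\psi$. This is the density
of the angle with $v$ under the probability measure proportional to
$\ip qv_+^j\,dq$. It is therefore enough to find $\xi$ such that the law of
$\angle(P,\xi)$ is at least $c\varrho(\psi)\,d\psi$.

\emph{Step 2: small angles.} Let $\Phi=\angle(P,e)$. By \eqref{eq:pole} and
concavity, $f(e+s\omega)$ is non-increasing in $s\geq0$ for every unit vector
$\omega\perp e$. Moreover,
\[
 f(\cos\psi\,e+\sin\psi\,\omega)=\cos^j\psi\;f(e+\tan\psi\,\omega).
\]
Thus $\Phi$ has density $h\varrho$, where $h$ is non-increasing. Let
$\psi_1=\sup\{\psi\st h(\psi)\geq1/10\}$. The choice $\xi=e$ gives the
required bound on $[0,\psi_1)$. Note also that $\Prob(\Phi>\psi_1)\leq1/10$.
It remains to find a choice of $\xi$ that works on $[\psi_1,\pi/2]$, since we
can then use each of the two choices with probability $1/2$.

\emph{Step 3: concentration.} Let $G$ be as in Lemma~\ref{lem:BL}. By
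homogeneity, $G/|G|$ has the law of $P$, and $|G|^2$ has the $\chi^2$
distribution with $N$ degrees of freedom. The function
$x\mapsto\angle(x,e)$ has gradient of length $1/|x|$ almost everywhere, so
\[
 \Var\Phi\leq\Ex|G|^{-2}=\frac1{N-2}\leq\frac3N.
\]
Let $\omega$ be a uniform unit vector in $e^\perp$, independent of $P$, and
put $\eta=\ip P\omega$. Since $h$ is non-increasing,
\[
 \Ex\eta^2=\frac{\Ex\sin^2\Phi}{m-1}
 \leq\frac1{m-1}\int_0^{\pi/2}\sin^2\psi\,\varrho(\psi)\,d\psi=\frac1N.
\]
Given $P$, the law of $\eta$ is symmetric. With $\eps=6/\sqrt N$,
Chebyshev's inequality shows that the event
\[
 \mathcal G=\{\Phi\leq\psi_1,\ |\Phi-\Ex\Phi|\leq\eps,\
 -\eps\leq\eta\leq0\}
\]
has probability at least
$\frac12(1-\frac1{10}-\frac1{12}-\frac1{36})\geq\frac13$.

We also need an upper bound for $\varrho$. Its mode $\psi_0$ satisfies
$\cos^2\psi_0=j/(N-2)$, and
\[
 -(\ln\varrho)''(\psi)=\frac j{\cos^2\psi}+\frac{m-2}{\sin^2\psi}\geq N-2.
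\]
On $[\psi_0,\psi_0+1/(2\sqrt N)]$ we have $\cos\psi\geq\frac12\cos\psi_0$ and
$\sin\psi\geq\sin\psi_0$. So this second derivative is at most $5N$ in
absolute value there, which forces $\varrho(\psi_0)\leq C\sqrt N$. Hence
\begin{equation}\label{eq:envelope}
 \varrho(\psi)\leq C\eps^{-1}\exp\big(-2(\psi-\psi_0)^2/\eps^2\big).
\end{equation}

\emph{Step 4: large angles.} For $0\leq\beta\leq\pi/2$, let
$\xi_\beta=\cos\beta\,e+\sin\beta\,\omega$ and
$\Phi_\beta=\angle(P,\xi_\beta)$. Then
\[
 \cos\Phi_\beta=\cos\Phi\cos\beta+\eta\sin\beta.
\]
On $\mathcal G$, the function $\beta\mapsto\Phi_\beta$ is non-decreasing and
$1$-Lipschitz, with $\Phi_0\leq\psi_1$ and $\Phi_{\pi/2}\geq\pi/2$. We compare
it with the deterministic non-decreasing function
\[
 \alpha(\beta)=\arccos(\cos\psi_-\cos\beta),\qquad
 \text{where }\psi_-=(\Ex\Phi-\eps)_+.
\]
Note that $\beta\leq\alpha(\beta)\leq\pi/2$. On $\mathcal G$,
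\begin{equation}\label{eq:compare}
 \alpha(\beta)\leq\Phi_\beta\leq\alpha(\beta)+5\eps.
\end{equation}
The first inequality is immediate from the cosines. For the second, observe
that $\Phi_\beta$ and $\alpha(\beta)$ are the angles that the points
\[
 \Big(\cos\Phi,\ \eta,\ \sqrt{\sin^2\Phi-\eta^2}\Big)
 \quad\text{and}\quad(\cos\psi_-,\ 0,\ \sin\psi_-)
\]
of $\Se^2$ make with $(\cos\beta,\sin\beta,0)$. These two points are within
spherical distance $3\eps$ and $2\eps$, respectively, of
$(\cos\Phi,0,\sin\Phi)$.

Denote derivatives in $\beta$ by primes. On $\mathcal G$, whenever $\beta>0$
and $\Phi_\beta\leq\pi/2$, we have
\[
 \Phi_\beta'=\frac{\cos\Phi\sin\beta+|\eta|\cos\beta}{\sin\Phi_\beta}
 \leq\alpha'+\frac\eps{\sin\alpha}.
\]
As $\Phi_\beta'\leq1$ and $\sin\alpha\geq2\alpha/\pi$, this implies
$\Phi_\beta'\leq\alpha'+3\eps/(\eps+\alpha)$. Together with
\eqref{eq:envelope} and \eqref{eq:compare}, we get
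\begin{equation}\label{eq:u}
 \varrho(\Phi_\beta)\Phi_\beta'\leq Cu(\beta),\quad\text{where }
 u=\frac1\eps e^{-(\alpha-\psi_0)^2/\eps^2}
 \Big(\alpha'+\frac{3\eps}{\eps+\alpha}\Big).
\end{equation}

We claim that $\int_0^{\pi/2}u\,d\beta\leq C$. The term with $\alpha'$
contributes at most $\sqrt\pi$. For the other term we use the inequalities
\[
 \eps+\psi_0\leq(\eps+\alpha)\big(1+|\alpha-\psi_0|/\eps\big),\qquad
 (1+x)e^{-x^2}\leq2e^{-x^2/2},
\]
and $|\alpha-\psi_0|\geq(\beta-\psi_0)_+$. They bound its contribution by
\[
 \frac6{\eps+\psi_0}\int_0^\infty
 \exp\Big(-\frac{(\beta-\psi_0)_+^2}{2\eps^2}\Big)d\beta\leq8.
\]

Now choose $\beta$ with density proportional to $u$, independently of
$(P,\omega)$, and let $\xi=\xi_\beta$. Let $I\subseteq[\psi_1,\pi/2]$ be a
Borel set. For every outcome $(P,\omega)$ in $\mathcal G$, \eqref{eq:u} shows
that the conditional probability of $\Phi_\beta\in I$ is at least
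\[
 c\int_0^{\pi/2}\mathbf 1_I(\Phi_\beta)\varrho(\Phi_\beta)\Phi_\beta'\,d\beta
 =c\int_I\varrho(\psi)\,d\psi.
\]
Since $\Prob(\mathcal G)\geq1/3$, the proof is complete.
\end{proof}

We now fix a spherically convex body $K=\KK\cap\Se^n$, and put $L=10N$. Apply
John's theorem to the convex body $A=\KK\cap\B\subset\R^N$. It gives a point
$z_0$ and an origin-centered ellipsoid $E$ with
$z_0+E\subseteq A\subseteq z_0+NE$. Choose an orthonormal basis
$e_1,\dots,e_N$ in which the norm with unit ball $E$ is
\[
 \|x\|_E^2=\sum_i x_i^2/r_i^2,\qquad r_1\geq\dots\geq r_N>0.
\]
Since $o\in A$, we have $z_0\in NE$, and so $A\subseteq2NE$. Thus
\begin{equation}\label{eq:outer}
 \|x\|_E\leq2N|x|\qquad\text{for all }x\in\KK.
\end{equation}
In particular $r_1\geq1/(2N)$.

Let $\KK'\subseteq\KK$ be the cone generated by
$A'=(1-\frac1N)A+\frac1Nz_0$. It is closed and convex, because $A'$ is a
convex body that does not contain $o$. From $A'+\frac1NE\subseteq A$ and
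$A'\subseteq\B$ we obtain
\begin{equation}\label{eq:inner}
 x+\frac{|x|}NE\subseteq\KK\qquad\text{for all }x\in\KK',
\end{equation}
and
\begin{equation}\label{eq:measure}
 \sigma(\KK'\cap\Se^n)\geq\frac{\vol(A')}{\vol(\B)}
 =\Big(1-\frac1N\Big)^N\sigma(K)\geq\frac14\sigma(K).
\end{equation}

The next lemma allows us to use nearly orthogonal maps in place of rotations.
The permitted error does not depend on the numbers $r_i$.

\begin{lem}\label{lem:QR}
For every linear map $M$ with $\|M-I\|\leq2L^{-6}$ there is a rotation
$Q\in SO(N)$ such that
\[
 M(x+h)\in Q\KK\qquad\text{whenever }x\in\KK'\text{ and }
 \|h\|_E\leq\frac{|x|}{4N}.
\]
\end{lem}

\begin{proof}
Let $\kappa=\|M-I\|$, so that $\sqrt\kappa\leq1/(8N^3)$. The Gram--Schmidt
process gives $M=QT$, where $Q\in SO(N)$ and $T$ is upper triangular with
positive diagonal. The entry $T_{ll}$ is the distance of the $l$-th column of
$M$ from the span of the previous columns, so $T_{ll}\geq1-\kappa$. The
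$l$-th column of $T$ has length at most $1+\kappa$. Hence all entries of
$T-I$ have absolute value at most $2\sqrt\kappa$.

Since $r_i\geq r_l$ for $i\leq l$, every vector $y$ satisfies
\[
 \frac{|((T-I)y)_i|}{r_i}\leq2\sqrt\kappa\sum_{l\geq i}\frac{|y_l|}{r_l}
 \leq2\sqrt{\kappa N}\,\|y\|_E.
\]
So $\|(T-I)y\|_E\leq2N\sqrt\kappa\,\|y\|_E$. By \eqref{eq:outer}, we have
$\|x+h\|_E\leq3N|x|$, and therefore
\[
 \|T(x+h)-x\|_E\leq\frac{|x|}{4N}+6N^2\sqrt\kappa\,|x|\leq\frac{|x|}N.
\]
By \eqref{eq:inner}, $T(x+h)\in\KK$.
\end{proof}

Let $m\geq1$ be the number of indices with $r_i\geq L^{-16}$, and let
$j=N-m$. Let $X$ be the span of the \emph{long} directions $e_1,\dots,e_m$,
and $Y$ the span of the \emph{thin} directions $e_{m+1},\dots,e_N$. We write
points of $\R^N$ as $(p,y)\in X\oplus Y$, and $\B_Y$ for the unit ball of $Y$.
For a unit vector $v\in X$ and a set $D\subset Y$, define the \emph{wedge}
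\[
 W(v,D)=\{\lambda(p,y)\st\lambda\geq0,\ \ip pv=1,\ |p|\leq L^7,\ y\in D\}.
\]

\begin{lem}\label{lem:wedge}
Suppose that $j\geq1$. Let $D\subseteq L^{-6}\B_Y$ be non-empty and compact,
and put $D^+=D+2L^{-8}\B_Y$. Then $W(v,D)$ can be covered by at most
\[
 CN\ln N\,\frac{\vol_j(D^+)}{s_j\,\sigma(K)}
\]
rotated copies of $\KK$.
\end{lem}

\begin{proof}
For $(p,y)\in\KK$, \eqref{eq:outer} gives $|y|\leq2NL^{-16}|(p,y)|$, and
hence $|y|\leq|p|$. So the function
\[
 f(p)=\vol_j\{y\in Y\st(p,y)\in\KK'\}
\]
is finite and upper semicontinuous. By the Brunn--Minkowski inequality, it
satisfies the hypotheses of Lemma~\ref{lem:average}. Let $\mu$ be the
resulting measure on $O(X)$.

Integration in polar coordinates gives
\[
 \int_{\Se^{m-1}}f\geq N\vol(\KK'\cap\B)=s_n\,\sigma(\KK'\cap\Se^n),\qquad
 \int_{\Se^{m-1}}\ip qv_+^j\,dq=\frac{s_n}{s_j}.
\]
For the second formula, integrate a radial function over
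$\R^N=\R^{m-1}\oplus\R^{j+1}$, using polar coordinates in $\R^{j+1}$ first.
By \eqref{eq:average} and \eqref{eq:measure},
\begin{equation}\label{eq:frac}
 \int f(R^{-1}p)\,d\mu(R)\geq c\,s_j\,\sigma(K)
 \qquad\text{whenever }\ip pv=1.
\end{equation}

\emph{The net.} In the hyperplane $\{\ip pv=1\}$ of $\R^N$, take a
rectangular grid of spacing $L^{-18}$ along an orthonormal basis of
$X\cap v^\perp$, and of spacing $L^{-2}r_i$ along each thin direction $e_i$.
Round each point of $W(v,D)$ that lies in this hyperplane to a nearest grid
point, and let $\Lambda$ be the finite set so obtained. Every
$(p,y)\in\Lambda$ satisfies $|p|\leq2L^7$ and $y\in D+L^{-16}\B_Y$.

\emph{The aligned copies.} For $R\in O(X)$, let $\tilde R\in SO(N)$ act as
$R$ on $X$, multiply $e_N$ by $\det R$, and fix the other thin directions.
For $a\in Y$, let
\[
 S_a(p,y)=(p,\,y+\ip pv\,a).
\]
A point $(p,y)$ with $\ip pv=1$ lies in $S_a\tilde R\KK'$ if and only if
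$\tilde R^{-1}(p,y-a)\in\KK'$. If this holds and $(p,y)\in\Lambda$, then
\eqref{eq:outer} gives $\|(o,y-a)\|_E\leq2N\cdot2|p|\leq L^8$.

This has two consequences. First, $|y_i-a_i|\leq L^8r_i$ for every thin
direction. So each set $S_a\tilde R\KK'$ contains at most
\[
 (4L^{25}+1)^{m-1}(2L^{10}+1)^j\leq L^{26N}
\]
points of $\Lambda$. Second, $|y-a|\leq L^{-8}$, and so $a\in D^+$.

Give $O(X)\times D^+$ the product of $\mu$ and Lebesgue measure, which has
total mass $\vol_j(D^+)$. By the second consequence, for $(p,y)\in\Lambda$
the set of pairs $(R,a)$ with $(p,y)\in S_a\tilde R\KK'$ has measure exactly
$\int f(R^{-1}p)\,d\mu(R)$. By \eqref{eq:frac} and Lemma~\ref{lem:LS}, the
net $\Lambda$ is covered by at most
\[
 (1+26N\ln L)\,\frac{\vol_j(D^+)}{c\,s_j\,\sigma(K)}
\]
sets $S_a\tilde R\KK'$ with $a\in D^+$.

\emph{From shears to rotations.} For each of these pairs $(R,a)$, the map
$M=\tilde R^{-1}S_a\tilde R$ satisfies $\|M-I\|=|a|\leq2L^{-6}$. Let $Q$ be
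the rotation given by Lemma~\ref{lem:QR}. We claim that the cones
$\tilde RQ\KK$ cover $W(v,D)$.

It suffices to consider a point of the wedge in the hyperplane
$\{\ip pv=1\}$. Write it as $x_0+\Delta$, where $x_0\in\Lambda$ is its
rounding. For one of the chosen pairs we have $x_0=S_a\tilde Rx$ with
$x\in\KK'$, and then $|x|\geq1$. Put $h=\tilde R^{-1}\Delta$. By the choice
of the spacings, and because $r_i\geq L^{-16}$ in all long directions,
\[
 \|h\|_E\leq\sqrt N\,L^{-2}\leq\frac{|x|}{4N}.
\]
As $\Delta\perp v$, we have $S_a\Delta=\Delta$. Therefore
\[
 x_0+\Delta=S_a\tilde R(x+h)=\tilde RM(x+h)\in\tilde RQ\KK.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sphere}]
Suppose first that $j=0$. Then \eqref{eq:inner} gives
$K_{-\delta}\supseteq\KK'\cap\Se^n$ with $\delta=L^{-17}$. Since
$\ln(1/\Omega(\delta/2))\leq Cn\ln n$, the result follows from
\eqref{eq:measure} and Theorem~\ref{thm:Naszodi}.

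Now let $j\geq1$, and put $\delta=L^{-6}$. By Lemma~\ref{lem:wedge}, it is
enough to cover $\Se^n$ by rotated copies of wedges $W(v,D)$, with
$D\subseteq\delta\B_Y$, in such a way that the numbers $\vol_j(D^+)$ add up
to at most $5s_j$. Let $Z=\R e_m\oplus Y$, a space of dimension $j+1$. For
$x\in\Se^n$, let $z$ be its orthogonal projection to $Z$.

\emph{Points with $|z|\geq2L^{-7}$.} Take a maximal $\delta/2$-separated set
of points $q$ on the unit sphere of $Z$, in the spherical metric. The Voronoi
cell $V_q$ is spherically convex, and it lies between the caps of radii
$\delta/4$ and $\delta/2$ centered at $q$. Choose a rotation $G_q$ that fixes
$Z^\perp$ pointwise and takes $e_m$ to $q$, and let
\[
 D_q=\Big\{y\in Y\st\frac{e_m+y}{|e_m+y|}\in G_q^{-1}V_q\Big\}.
\]
This is a convex body with
$\frac\delta4\B_Y\subseteq D_q\subseteq\delta\B_Y$. Hence
$D_q^+\subseteq(1+8L^{-2})D_q$. Taking into account the Jacobian of the
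central projection, we get
\[
 \vol_j(D_q^+)\leq(1+8L^{-2})^j(1+\delta^2)^{(j+1)/2}\vol_j(V_q)
 \leq4\vol_j(V_q).
\]
So $\sum_q\vol_j(D_q^+)\leq4s_j$. If $z/|z|\in V_q$, then
$G_q^{-1}z=\lambda(e_m+y)$ with $y\in D_q$ and
$\lambda\geq|z|/2\geq L^{-7}$. It follows that $x\in G_qW(e_m,D_q)$.

\emph{Points with $|z|<2L^{-7}$.} Write $x=(p,y)$. Then $|y|<2L^{-7}$ and
$|p|\geq1/2$. For some $v\in\{\pm e_1,\dots,\pm e_m\}$ we have
$\ip pv\geq1/(2\sqrt N)$, and then
\[
 \frac{|y|}{\ip pv}\leq4\sqrt N\,L^{-7}\leq\delta,\qquad
 \frac{|p|}{\ip pv}\leq2\sqrt N\leq L^7.
\]
So these points are covered by the $2m$ wedges $W(\pm e_i,\delta\B_Y)$. Their
total contribution is at most
\[
 2m(2\delta)^j\vol_j(\B_Y)\leq4N\delta\,s_j\leq s_j.
\]

Altogether, at most $CN\ln N/\sigma(K)$ rotated copies of $K$ cover $\Se^n$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:order}]
The upper bound is Theorem~\ref{thm:sphere}. For the lower bound we may
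assume that $n$ is large. Take $K\subset\R^n$ and $F$ from
Proposition~\ref{prop:local}, and put $K_1=(1-\frac1n)K$. Then
$K_1+\frac1{4n}\B\subseteq K$. For $s>0$, let
\[
 \pi_s(x)=\frac{(sx,1)}{|(sx,1)|}\in\Se^n,\qquad x\in\R^n.
\]
The set $K^{(s)}=\pi_s(K_1)$ is a spherically convex body. As $s\to0$ with
$n$ fixed, $s_n\,\sigma(K^{(s)})=(1+o(1))s^n\vol(K_1)$.

Suppose that $Q_1K^{(s)},\dots,Q_MK^{(s)}$ cover $\Se^n$, and let $G$ be any
rotation. If $GQ_iK^{(s)}$ meets $\pi_s(\B)$ and $s$ is small, then
$GQ_i\pi_s(o)=\pi_s(a_i)$ for some $a_i\in3\B$. Write $GQ_i$ as an orthogonal
map $U_i$ of $\R^n$, followed by the plane rotation that takes $\pi_s(o)$ to
$\pi_s(a_i)$. This shows that
\[
 \pi_s^{-1}\big(GQ_i\,\pi_s(x)\big)=U_ix+a_i+O(s^2),
\]
uniformly in $x\in\B$, $a_i\in3\B$ and $U_i$. So for small $s$ the sets
$U_iK+a_i$ cover $\B$, and Proposition~\ref{prop:local} gives
\[
 \sum_{i=1}^M(F\circ\pi_s^{-1})\big(GQ_i\,\pi_s(o)\big)\geq n\ln n,
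\]
where $F\circ\pi_s^{-1}$ is taken to be zero outside the image of $\pi_s$.
Average this over $G$. The Jacobian of $\pi_s$ is at most $s^n$, so
$Ms^n\int F\geq s_n\,n\ln n$. Hence
\[
 M\sigma(K^{(s)})\geq(1-o(1))\frac{\vol(K_1)}{\int F}\,n\ln n
 \geq c\,n\ln n
\]
for all sufficiently small $s$.
\end{proof}

\end{document}
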